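\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\alph*)}}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\newcommand{\Bp}{B_{\mathrm{dR}}^+}
\newcommand{\Bd}{B_{\mathrm{dR}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
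\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\ph}{\varphi}
\newcommand{\der}{\mathrm{der}}
\newcommand{\pT}{\langle T^{1/p^\infty}\rangle}

\begin{document}

\title{Uniformization of $G$-bundles and of local systems over perfectoid rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fargues conjectured that the Beauville--Laszlo map from the $\Bp$-affine Grassmannian to the stack of $G$-bundles on the Fargues--Fontaine curve is surjective locally for the smooth topology. Over a $p$-adic field, we show that this holds precisely when $G$ is semisimple, that the \'etale topology then suffices, and that for $\SL_n$ and $\Symp_{2n}$ so does the analytic topology. We also show that every $\bZ_p$-local system over a perfectoid $\bQ_p$-algebra is a direct summand of the Tate module of an abelian scheme. In particular, all $p$-adic Galois representations of perfectoid fields of characteristic $0$ come from geometry. Both results follow from an approximation theorem in the style of Elkik for nonlinear Frobenius equations.
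\end{abstract}

\maketitle
\tableofcontents

\section{The Beauville--Laszlo map}\label{sec:intro}

For a semisimple group $G$ and a smooth projective curve with a marked point, the affine Grassmannian uniformizes the moduli of $G$-bundles. Indeed, by a theorem of Drinfeld and Simpson \cite[Theorem 3]{DS95}, a family of $G$-bundles becomes trivial away from the point after an \'etale cover of the base, granted that the characteristic does not divide $\#\pi_1(G)$. Much of the interest of the affine Grassmannian stems from this theorem.

In the geometric local Langlands program, one fixes a nonarchimedean local field $K$ and a reductive $K$-group $G$. A perfectoid $K$-algebra pair $(A,A^+)$ with tilt $S=\Spa(A^\flat,A^{\flat+})$ has a relative Fargues--Fontaine curve $X_S$, on which $\Spa(A,A^+)$ is a Cartier divisor $D$. By a \emph{$G$-bundle over $A$} we mean a $G$-bundle on $X_S$. Regluing the trivial bundle along $D$ gives the \emph{Beauville--Laszlo map}
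\[
\Gr_G^{\Bp}(A)\longrightarrow \Bun_G(S),
\]
and we say that the bundles in its essential image are \emph{trivial away from $D$}. \v{C}esnavi\v{c}ius and Youcis showed in \cite[Theorem 3.1]{CY23} that every point of $\Gr_G^{\Bp}$ comes from the loop group $LG\colon A\mapsto G(\Bd(A))$ locally in the analytic topology. We are concerned with the remaining half of the uniformization, namely, with the topology in which a $G$-bundle comes from $\Gr_G^{\Bp}$.

Over algebraically closed fields no localization is needed, by Fargues \cite[th\'eor\`eme 7.1]{Far20} and Ansch\"utz \cite[Theorem 6.5]{Ans19}. For families, Fargues conjectured in \cite[Conjecture 3.8]{Far16} that the smooth topology suffices. Fargues and Scholze proved in \cite[Proposition III.3.1]{FS24} that the pro-\'etale topology does. Their argument modifies a bundle until it comes from a pro-\'etale $G(K)$-torsor and then trivializes this torsor, which in general requires a cover with infinite profinite fibers. Our first goal is to dispense with such covers.

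\begin{enumerate}[label={\upshape(\arabic*)}]
\item If $G$ is semisimple with $\#\pi_1(G)$ invertible in $K$, then every $G$-bundle is trivial away from $D$ \'etale locally on $\Spa(A,A^+)$. Around a point at which $G$ is totally isotropic and the bundle is trivial away from $D$, the analytic topology suffices. For $\SL_n$ and $\Symp_{2n}$ it always suffices. See Theorem \ref{thm:DS}.
\item If $G$ is not semisimple, then neither the \'etale nor the smooth topology suffices, see Proposition \ref{prop:fail}. For $p$-adic $K$, this and (1) decide the conjecture of Fargues for every $G$.
\end{enumerate}
Our second goal is to uniformize local systems by the same method, and here the result is global.
\begin{enumerate}[label={\upshape(\arabic*)},start=3]
\item Over a perfectoid $\bQ_p$-algebra $A$, every $\bZ_p$-local system is a direct summand of the Tate module of an abelian $A$-scheme. Every $\bZ_p$-local system with a perfect alternating pairing into $\bZ_p(1)$ becomes, over a finite \'etale cover, the entire Tate module of a principally polarized abelian scheme. See Theorem \ref{thm:tate}.
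\end{enumerate}
For instance, (3) applies to every continuous $p$-adic representation of $\mathrm{Gal}(\overline{\bQ}_p/\bQ_p(\mu_{p^\infty}))$, the abelian variety being defined over the completion of $\bQ_p(\mu_{p^\infty})$. The constraints that $p$-adic Hodge theory imposes on Tate modules over local fields thus have no counterpart for direct summands over perfectoid fields. One may view this as a nonabelian relative of the results of Coates and Greenberg \cite{CG96} on the image of the Kummer map over deeply ramified fields.

For both (1) and (3), we solve the problem in the limit of a tower of perfectoid rings and then pass to a finite level. In \cite{CY23} the analogous passage rests on the algebraization and approximation results of \cite{Elk73}, \cite{GR03}, and \cite{BC22}. These do not suffice here: a nontrivial local system may become trivial in the limit, so $\Bun_G$ does not behave as if it were finitely presented. We prove in Theorem \ref{thm:approx} that the \emph{unobstructed} solutions of Frobenius equations may nevertheless be approximated. The closest earlier result that we know is the formal smoothness in the Jacobian criterion \cite[Section IV.4]{FS24}, which extends unobstructed sections off Zariski closed subspaces. We do not address the two questions about $\Gr_G^{\Bp}$ itself that are raised in \cite{CY23}, nor the case when the characteristic of $K$ divides $\#\pi_1(G)$.

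\section{The description in terms of annuli}\label{sec:annuli}

We will work with an explicit presentation of $X_S$, which we recall from \cite[Sections 5--6]{KL15} and \cite[Section II.1]{FS24}. Let $\pi\in\cO_K$ be a uniformizer, and let $q$ and $p$ be the cardinality and the characteristic of the residue field. For a perfectoid $K$-algebra $A$, the kernel of Fontaine's map $\theta\colon W_{\cO_K}(A^{\flat\circ})\to A^\circ$ is generated by an element
\[
\xi=\pi-[\varpi_0]w,
\]
where $w$ is a unit and $\varpi_0$ is a pseudouniformizer of $A^\flat$. We set $s:=1+\frac1p\in(1,q)$ and $\varpi:=\varpi_0^s$, and we normalize the spectral norm of $A^\flat$ by $|\varpi^{\pm1}|=2^{\mp1}$. For $r\in\{1,q\}$, the formula
\[
\textstyle\big\|\sum_n[a_n]\pi^n\big\|_r:=\sup_n|a_n|^r2^{-n}
\]
defines a submultiplicative nonarchimedean norm on $W_{\cO_K}(A^{\flat\circ})[\frac1{\pi[\varpi]}]$. We let $B(A)$ be the completion for $\max(\|\cdot\|_1,\|\cdot\|_q)$ and let $C(A)$ be the completion for $\|\cdot\|_1$. Since $\varpi_0$ is unique up to a unit of $A^{\flat\circ}$, these Banach $K$-algebras are functorial in $A$, with contractive transition maps. We denote their norms, as well as the maximum norms on vectors and matrices, by $\|\cdot\|$. The identity and the $q$-Frobenius induce contractive $K$-algebra maps with dense images
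\[
\iota,\ph\colon B(A)\to C(A).
\]

Geometrically, $B(A)$ is the coordinate ring of an annulus, $\iota$ and $\ph$ correspond to its two boundary circles, and $X_S$ results from gluing the latter, see \cite[Proposition II.1.16]{FS24}. Thus, a vector bundle on $X_S$ is a finite projective $B(A)$-module $M$ with an isomorphism $\ph^*M\cong\iota^*M$, and its $H^1$ is the cokernel of $\ph-\iota\colon M\to\iota^*M$. Likewise, by the Tannakian formalism, a $G$-bundle over $A$ is a right $G$-torsor $\cE$ over $\Spec B(A)$ with an isomorphism $\ph^*\cE\cong\iota^*\cE$. None of this depends on $A^+$.

The divisor $D$ is cut out by the nonzerodivisor $\xi\in B(A)$, and the $\xi$-adic completion of $B(A)$ is $\Bp(A)$. The element $t:=\pi/([\varpi_0]w)$ satisfies $\|t\|_1\le2^{1/s-1}<1$ and $\|t^{-1}\|_q\le2^{1-q/s}<1$. Hence $\iota(\xi)$ and $\ph(\xi)$ are units, and $\eta:=\pi/\xi=1/(1-t^{-1})$ satisfies
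\begin{equation}\label{eq:eta}
\kappa:=\max(\|\iota(\eta)\|,\|\ph(\eta)-1\|)<1.
\end{equation}
By Beauville--Laszlo gluing \cite[Lemma 2.2.11]{BC22} and the modular description \cite[Proposition 2.1]{CY23}, a $G$-bundle $\cE$ is trivial away from $D$ if and only if there is a
\[
\textstyle\tau\in\cE(B(A)[\frac1\xi])\quad\text{with}\quad\ph(\tau)=\iota(\tau).
\]

By a \emph{tower} we mean a filtered direct system $(A_i)$ of perfectoid $K$-algebras with an initial term $A_0$. Its \emph{limit} is the perfectoid $K$-algebra $A_\infty:=(\varinjlim_iA_i^\circ)^\wedge[\frac1\pi]$. We abbreviate $B(A_i)$ and $C(A_i)$ to $B_i$ and $C_i$, also for $i=\infty$.

\begin{lemma}\label{lem:basic}
Let $A$ be a perfectoid $K$-algebra and let $(A_i)$ be a tower.
\begin{enumerate}
\item\label{b:mono} Each $y\in C(A)$ is a limit of finite sums of monomials $[a]\pi^n$ of norm $\le\|y\|$.
\item\label{b:split} Each $y\in C(A)$ equals $\ph(y_+)+\iota(y_-)$ for some $y_\pm\in B(A)$ with $\|y_\pm\|\le\|y\|$.
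\item\label{b:ample} The map $\ph-\iota\colon\xi^{-1}B(A)\to C(A)$ is surjective.
\item\label{b:limit} The map $\varinjlim_iB_i\to B_\infty$ has dense image, and the norm in $B_j$ of an element of $B_i$ decreases to its norm in $B_\infty$ as $j$ grows. The same holds for $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Finite sums $\sum_n[a_n]\pi^n$ are dense, and the norm of such a sum is the maximum of the norms of its terms. This gives \ref{b:mono}. Since the Teichm\"uller map is continuous, it also reduces \ref{b:limit} to the corresponding claims for the $A_i^\flat$, which hold because $A_\infty^\flat=(\varinjlim_iA_i^{\flat\circ})^\wedge[\frac1\varpi]$.

By \ref{b:mono} and completeness, it suffices to show \ref{b:split} for $y=[a]\pi^n$. If $|a|\ge1$, we take $y_+=[a^{1/q}]\pi^n$ and $y_-=0$. If $|a|<1$, we take $y_+=0$ and $y_-=[a]\pi^n$.

For \ref{b:ample}, we set $x:=\eta y_++(\eta-1)y_-$. Then $\xi x\in B(A)$ has norm $\le\|y\|$, and \eqref{eq:eta} gives $\|\ph(x)-\iota(x)-y\|\le\kappa\|y\|$. We conclude by successive approximation.
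\end{proof}

We will often use \ref{b:limit} in the following form: finitely many strict upper bounds on the norms of elements defined at a finite level hold at every large level $j$ as soon as they hold in the limit. In particular, a matrix over $B_i$ or $C_i$ that has a left or a right inverse in the limit has one for large $j$.

\section{Approximation for Frobenius equations}\label{sec:approx}

We fix a tower $(A_i)$ and consider the following data:
\begin{equation}\label{eq:data}
\begin{gathered}
\text{a smooth affine $B_0$-scheme $Z$, a smooth affine $C_0$-scheme $Y$,}\\
\text{and smooth $C_0$-morphisms $\alpha\colon\ph^*Z\to Y$ and $\beta\colon\iota^*Z\to Y$.}
\end{gathered}
\end{equation}
For a perfectoid $A_0$-algebra $A$, the set of solutions of the associated Frobenius equation is
\[
\cM(A):=\{z\in Z(B(A)) : \alpha(\ph(z))=\beta(\iota(z))\}.
\]
It inherits a topology from $B(A)$. For a $z\in\cM(A)$ with image $y\in Y(C(A))$, we have the linearization
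\[
L_z\colon z^*T_Z\to y^*T_Y,\qquad v\mapsto d\alpha(\ph(v))-d\beta(\iota(v)),
\]
where the tangent bundles are relative to $B_0$ and $C_0$. We call $z$ \emph{unobstructed} if the linearization at the image of $z$ in $\cM(A')$ is surjective for every perfectoid $A$-algebra $A'$. For example, if $\alpha$ and $\beta$ are isomorphisms, then $Z$ descends to the curve, $\cM$ is its functor of sections, and the cokernel of $L_z$ is the $H^1$ of the vector bundle $z^*T_Z$.

\begin{thm}\label{thm:approx}
For a tower $(A_i)$ and data \eqref{eq:data}, every unobstructed $z\in\cM(A_\infty)$ lies in the closure of the image of $\varinjlim_i\cM(A_i)$. In particular, if such a $z$ exists, then $\cM(A_j)\ne\emptyset$ for large $j$.
\end{thm}

We will use Newton's method, for which we need to solve the linearized equation at a finite level with a bound that is fixed \emph{before} the approximate solution is chosen. We say that a map of Banach spaces is \emph{$\Gamma$-surjective} if every $y$ has a preimage of norm $\le\Gamma\|y\|$. The treatment of the extreme monomials in the following proof is modeled on \cite[Section 6.2]{KL15}.

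\begin{lemma}\label{lem:linear}
Let $P$ and $Q$ be right invertible $n\times m$ matrices over $C_\infty$ such that
\[
L:=P\ph-Q\iota\colon B(A)^m\to C(A)^n\quad\text{is surjective for}\quad A=A_\infty\pT.
\]
There is a $\Gamma\ge1$ with the following property. If matrices $P_0$, $Q_0$ over some $C_i$ satisfy $\|P_0-P\|<\frac1{2\Gamma}$ and $\|Q_0-Q\|<\frac1{2\Gamma}$ in $C_\infty$, then $L_0:=P_0\ph-Q_0\iota\colon B_j^m\to C_j^n$ is $\Gamma$-surjective for every large $j$.
\end{lemma}

\begin{proof}
By density, there are matrices $P'$, $Q'$ over some $B_i$ with $\|P\ph(P')-1\|<\frac14$ and $\|Q\iota(Q')-1\|<\frac14$. By the open mapping theorem, there is a $\Gamma_0>\max(1,\|P'\|,\|Q'\|)$ such that, over $A_\infty\pT$, every vector of norm $\le1$ has an $L$-preimage of norm $<\Gamma_0$. We claim that $\Gamma:=2\Gamma_0$ works.

Set $u:=\pi/[\varpi]$ and let $e$ be a standard basis vector. We first show that, for large $j$, for every $k\in\bZ$ and every $a\in A_j^{\flat\circ}$ there is a
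\begin{equation}\label{eq:mode}
\textstyle v\in B_j^m\quad\text{with}\quad\|v\|\le\Gamma_0\quad\text{and}\quad\|L_0(v)-[a]u^ke\|\le\frac14.
\end{equation}
The bounds $\|P_0\ph(P')-1\|<\frac14$ and $\|Q_0\iota(Q')-1\|<\frac14$ hold in the limit, so they hold for large $j$. For $k\ge0$, the vector $v:=[a^{1/q}\varpi^{-k/q}]\pi^kP'e$ satisfies
\[
\|v\|\le\Gamma_0,\qquad\ph(v)=[a]u^k\ph(P')e,\qquad\|\iota(v)\|\le2^{-k(1-1/q)}\Gamma_0.
\]
For $k\le0$, the vector $v:=-[a]u^kQ'e$ satisfies
\[
\|v\|\le\Gamma_0,\qquad\iota(v)=-[a]u^k\iota(Q')e,\qquad\|\ph(v)\|\le2^{k(q-1)}\Gamma_0.
\]
The norms of $P_0$ and $Q_0$ do not increase with $j$, so this settles \eqref{eq:mode} for all $k$ outside a finite set that does not depend on $a$ or $j$.

For each of the remaining $k$ we treat all $a$ at once. The tower $(A_j\pT)$ has limit $A_\infty\pT$. By density and the choice of $\Gamma_0$, there is a $v$ at a finite level of this tower that in the limit satisfies $\|v\|<\Gamma_0$ and $\|L(v)-[T^\flat]u^ke\|<\frac14$. The second bound persists when we replace $L$ by $L_0$, so both bounds hold for $L_0$ over $A_j\pT$ with $j$ large. The specialization $T^\flat\mapsto a$ is contractive and gives \eqref{eq:mode}.

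Every nonzero monomial of $C_j$ has the form $\pi^l[a]u^k$ with $\frac12<|a|\le1$, and its norm is then $>2^{-l-1}$. Thus, by $K$-linearity, if $y$ is a monomial multiple of $e$, then there is a $v$ with $\|v\|\le\Gamma\|y\|$ and $\|L_0(v)-y\|\le\frac12\|y\|$. By Lemma \ref{lem:basic}~\ref{b:mono} and the ultrametric inequality, the same holds for every $y\in C_j^n$. Successive approximation then gives the $\Gamma$-surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We first arrange that $y^*T_Y$ be free. We write $\cO_Y^n\cong T_Y\oplus\mathcal V$, let $\mathrm{pr}\colon\cO_Y^n\to\mathcal V$ be the projection, and replace $Y$ by the total space of $\mathcal V$. We replace $Z$ by $Z\times\bA^n\times\bA^n$, the point $z$ by $(z,0,0)$, and the maps $\alpha$ and $\beta$ by
\[
(x,w_1,w_2)\mapsto(\alpha(x),\mathrm{pr}(w_1))\quad\text{and}\quad(x,w_1,w_2)\mapsto(\beta(x),\mathrm{pr}(w_2)).
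\]
These maps are smooth, and new solutions project to old ones. The new linearization is the direct sum of $L_z$ and $(w_1,w_2)\mapsto\mathrm{pr}(\ph(w_1)-\iota(w_2))$, so Lemma \ref{lem:basic}~\ref{b:split} shows that $z$ stays unobstructed.

Next, by \cite[Tag 07CH]{SP}, there is a smooth affine $Z'\to Z$ that has a section and is such that $Z'$ is standard smooth over $B_0$. Replacing $Z$ by $Z'$ precomposes $L_z$ with a split surjection. We may thus assume that $Z\subset\bA^N$ is cut out by $f=(f_1,\dots,f_r)$ and that the Jacobian matrix $(J'\ \,J'')$ of $f$ has its $r\times r$ block $J'$ invertible on $Z$.

By density, after replacing $A_0$ by some $A_i$, there are functions $e=(e_1,\dots,e_n)$ on $Y$ whose differentials form a basis of $y^*\Omega_Y$. We represent $e\circ\alpha$ and $e\circ\beta$ by tuples $h_1$ and $h_2$ of polynomials over $C_0$, and we consider
\[
\Phi\colon B_j^N\to B_j^r\oplus C_j^n,\qquad x\mapsto\big(f(x),\ h_1(\ph(x))-h_2(\iota(x))\big).
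\]
In the limit we have $\Phi(z)=0$. If $J'(x)$ is invertible, then the columns of
\[
\Theta(x):=\begin{pmatrix}-J'(x)^{-1}J''(x)\\1\end{pmatrix}
\]
form a basis of the kernel of $df_x$. In this basis, the second component of $d\Phi_x$ is $P(x)\ph-Q(x)\iota$ with
\[
P(x):=(dh_1)_{\ph(x)}\,\ph(\Theta(x))\quad\text{and}\quad Q(x):=(dh_2)_{\iota(x)}\,\iota(\Theta(x)).
\]
For $x=z$ this operator is $L_z$. The matrices $P(z)$ and $Q(z)$ are right invertible because $\alpha$ and $\beta$ are smooth. Thus, Lemma \ref{lem:linear} applies to them and supplies a constant $\Gamma$.

Now let $x\in B_i^N$ have image sufficiently close to $z$, and let $j$ be large in terms of $x$. Over $A_j$ the matrix $J'(x)$ is invertible, and the norms of $x$ and $J'(x)^{-1}$ exceed those of $z$ and $J'(z)^{-1}$ by less than $1$. By Lemma \ref{lem:linear}, the operator $P(x)\ph-Q(x)\iota$ is $\Gamma$-surjective. We may solve $d\Phi_x(v)=(w_1,w_2)$ by starting from $(J'(x)^{-1}w_1,0)$ and correcting by an element of the kernel of $df_x$. It follows that $d\Phi_x$ is $\Gamma_1$-surjective over $A_j$ for a constant $\Gamma_1\ge1$ that depends on neither $x$ nor $j$. Since $\Phi$ is polynomial in $x$, $\ph(x)$, and $\iota(x)$, there is also a constant $\Gamma_2\ge1$, independent of $x$ and $j$, such that the remainder $\rho(v):=\Phi(x+v)-\Phi(x)-d\Phi_x(v)$ satisfies
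\[
\|\rho(v)-\rho(v')\|\le\Gamma_2\max(\|v\|,\|v'\|)\,\|v-v'\|\quad\text{for}\quad\|v\|,\|v'\|\le1.
\]
We fix a small $\delta>0$ with $\delta\Gamma_1^2\Gamma_2\le\frac12$, and we choose first $x$ and then $j$ so that, in addition, $\|\Phi(x)\|<\delta$ over $A_j$. Starting from $v_0:=0$, we choose $v_{k+1}$ with
\[
d\Phi_x(v_{k+1}-v_k)=-\Phi(x+v_k)\quad\text{and}\quad\|v_{k+1}-v_k\|\le\Gamma_1\|\Phi(x+v_k)\|.
\]
Then $\Phi(x+v_{k+1})=\rho(v_{k+1})-\rho(v_k)$, so induction gives $\|v_k\|\le\Gamma_1\delta$ and $\|\Phi(x+v_k)\|\le2^{-k}\delta$. The $x+v_k$ therefore converge to a zero $z_j\in B_j^N$ of $\Phi$, whose image in $B_\infty^N$ is as close to $z$ as we wish.

The point $z_j$ lies in $Z(B_j)$, and $y_1:=\alpha(\ph(z_j))$ and $y_2:=\beta(\iota(z_j))$ satisfy $e(y_1)=e(y_2)$. It remains to argue that $y_1=y_2$ after enlarging $j$. We embed $Y$ into an affine space with equations $g$ and lift $e$ to polynomials. There is a polynomial matrix $\Delta$ that restricts on the diagonal to the Jacobian matrix of $(g,e)$ and satisfies
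\[
\Delta(y_1,y_2)(y_1-y_2)=(g,e)(y_1)-(g,e)(y_2)=0.
\]
By the choice of $e$, the matrix $\Delta(y,y)$ is left invertible. If $z_j$ is close enough to $z$, then $\Delta(y_1,y_2)$ is left invertible in the limit, so also for large $j$, and then $y_1=y_2$.
\end{proof}

\section{The \'etale topology suffices}\label{sec:DS}

We recall that a semisimple group over a field is \emph{totally isotropic} if every simple factor of its adjoint group is isotropic.

\begin{thm}\label{thm:DS}
Let $G$ be a semisimple $K$-group with $\#\pi_1(G)$ invertible in $K$, let $(A,A^+)$ be a perfectoid $K$-algebra pair, and let $\cE$ be a $G$-bundle over $A$.
\begin{enumerate}
\item\label{DS:et} The bundle $\cE$ is trivial away from $D$ \'etale locally on $\Spa(A,A^+)$.
\item\label{DS:an} Let $x\in\Spa(A,A^+)$ have completed residue field $k_x$. If $G_{k_x}$ is totally isotropic and $\cE$ is trivial away from $D$ over $k_x$, then $\cE$ is trivial away from $D$ over a rational open neighborhood of $x$.
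\item\label{DS:SL} If $G$ is $\SL_n$ or $\Symp_{2n}$, then $\cE$ is trivial away from $D$ locally in the analytic topology.
\end{enumerate}
\end{thm}

Set $B_e(A):=B(A)[\frac1\xi]^{\ph=\iota}$. In combination with \cite[Theorem 3.1]{CY23}, the theorem says that, on perfectoid $K$-algebra pairs, $\Bun_G$ is the \'etale stackification of the groupoid quotient
\[
A\mapsto G(B_e(A))\backslash G(\Bd(A))/G(\Bp(A)),
\]
and that in case \ref{DS:SL} it is already the analytic stackification.

The idea of modifying a bundle by unipotent loops along a divisor over which the group is isotropic comes from the study of torsors on ordinary curves, see \cite{Gil02}, \cite{FP15}, and \cite{GPS21}. We use such loops to make a trivialization unobstructed.

\begin{proof}
The main case is \ref{DS:an}. The rational neighborhoods of $x$ form a tower $(A_i)$ with limit $F:=k_x$, and we freely replace $A_0=A$ by any $A_i$. The ring $O:=\Bp(F)$ is a complete discrete valuation ring with uniformizer $\xi$ and residue field $F$. We fix a trivialization $\tau$ of $\cE$ away from $D$ over $F$ and set $\fg:=\Lie G$.

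\smallskip
\emph{The unipotent loops.} Let $r$ be the split rank of $G_F$. The monomorphisms $\bG_m^r\to G$ are parametrized by a smooth $K$-scheme \cite[expos\'e XI, corollaire 4.2; expos\'e IX, section 6]{SGA3}, some affine open of which has an $F$-point. By \cite[Theorem 2.2.2]{BC22}, this open has an $A_i$-point, which lifts to $\Bp(A_i)$ by smoothness. We may therefore assume that there is a split torus $T\subset G_{\Bp(A_0)}$ such that $T_F$ is a maximal split torus. We choose a cocharacter $\nu$ of $T$ that is not orthogonal to any relative root of $G_F$. It defines a parabolic subgroup $U\rtimes M$ whose $F$-fiber is minimal. Over $O$, the group $M$ is the centralizer of $T$, and $M/T$ has an anisotropic special fiber.

As a pointed scheme, $U$ is isomorphic to the vector bundle $\Lie U$, see \cite[expos\'e XXVI, section 2]{SGA3}. Hence there is a smooth morphism $\epsilon\colon\bA^d\to U$ over $\Bp(A_0)$ that has a section and sends $0$ to $1$. For $n\ge1$ we set
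\[
\epsilon_n(t):=\nu(\xi)^{-n}\epsilon(t)\nu(\xi)^n.
\]
Since $\nu$ contracts $U$, the sets $\epsilon_n(O^d)$ exhaust $U(O[\frac1\xi])$.

We claim that there are $\gamma_1,\dots,\gamma_m\in G(K)$ with
\begin{equation}\label{eq:span}
\textstyle\sum_{k=1}^m\Ad(\gamma_k)\Lie U_F=\fg_F.
\end{equation}
Indeed, $G(K)$ is Zariski dense, so the span of all the $\Ad(\gamma)\Lie U_F$ is a subrepresentation of $\fg_F$. By total isotropy, over $\overline F$ our parabolic is proper in every simple factor. The highest root and the highest short root of a factor involve all of its simple roots, so they occur in $\Lie U$. By the action of the Weyl group, the subrepresentation contains every root space. Being an ideal, it also contains the differentials of the coroots. These span the Lie algebra of a maximal torus because $\#\pi_1(G)$ is invertible.

\smallskip
\emph{The Frobenius equation.} By the Grothendieck--Serre conjecture for discrete valuation rings \cite[Theorem 1]{Guo22}, the torsor $\cE_O$ is trivial. Thus, $\tau g_\infty\in\cE(O)$ for some $g_\infty\in G(O[\frac1\xi])$, which we may change on the right by $G(O)$. The properness of the flag variety gives $G(O[\frac1\xi])=U(O[\frac1\xi])M(O[\frac1\xi])G(O)$. Moreover, a reductive $O$-group $H$ with an anisotropic special fiber satisfies
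\begin{equation}\label{eq:BTR}
\textstyle H(O[\frac1\xi])=H(O)
\end{equation}
by the theorem of Bruhat--Tits--Rousseau (see \cite{Pra82} and \cite{Guo22}). By applying this to $M/T$ and using Hilbert 90, we get $M(O[\frac1\xi])=T(O[\frac1\xi])M(O)$. We may therefore assume that
\[
g_\infty=\epsilon_n(t^*)\lambda(\xi)\quad\text{with}\quad n\ge1,\quad t^*\in O^d,\quad\lambda\in X_*(T).
\]
The coset $g_\infty G(O)$ depends only on $t^*$ modulo a high power of $\xi$, so we may also assume that $t^*\in B(F)^d$.

Let $t=(t_0,\dots,t_m)$ consist of $m+1$ blocks of $d$ variables, and set
\[
\textstyle g(t):=\big(\prod_{k=1}^m\gamma_k\epsilon_n(t_k)\gamma_k^{-1}\big)\,\epsilon_n(t_0)\,\lambda(\xi)\ \in\ G(\Bp(A_0)[t][\frac1\xi]).
\]
Beauville--Laszlo gluing gives a $G$-torsor $\cF$ over $B_0[t]$ with a section $\sigma$ over $B_0[t][\frac1\xi]$ such that $\sigma g(t)$ is a section over the $\xi$-adic completion of $B_0[t]$. The scheme $Z:=\Isom_{B_0[t]}(\cF,\cE)$ is smooth and affine over $B_0$. The map
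\[
\textstyle a\colon Z[\frac1\xi]\to\cE[\frac1\xi],\qquad(t,h)\mapsto h(\sigma),
\]
is the projection from an affine space, so it is smooth. We obtain data \eqref{eq:data} by setting $Y:=\iota^*\cE\cong\ph^*\cE$, $\alpha:=\ph^*a$, and $\beta:=\iota^*a$. For a solution $z$, the section $a(z)$ is a trivialization of $\cE$ away from $D$. By Theorem \ref{thm:approx}, it therefore suffices to find an unobstructed $z\in\cM(F)$.

\smallskip
\emph{The unobstructed solution.} At $t=(t^*,0,\dots,0)$ we have $g(t)=g_\infty$. The isomorphism $\sigma\mapsto\tau$ over $B(F)[\frac1\xi]$ is then also defined over $O$, so it extends over $B(F)$. This gives a $z\in\cM(F)$ with $a(z)=\tau$. We use $\tau$ to identify $\cE[\frac1\xi]$ with $G$, compatibly with the gluing. Then
\[
\textstyle L_z=(\ph-\iota)\circ da,\quad\text{where}\quad da\colon z^*T_Z\to\fg\otimes_KB(F)[\frac1\xi]\quad\text{is $B(F)$-linear.}
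\]
It is enough to show that the image of $da$ contains $\fg\otimes\xi^{-1}B(F)$. Indeed, this containment persists over every perfectoid $F$-algebra, where Lemma \ref{lem:basic}~\ref{b:ample} then applies.

Since $a$ is smooth, the image contains $\fg\otimes\xi^NB(F)$ for some $N$, so we may check the containment after completing along $\xi$. There, the isomorphisms $\sigma g(t)\mapsto\tau g_\infty$ form a family of points of $Z$ that passes through $z$, and $a$ sends this family to $g_\infty g(t)^{-1}$. Differentiating in $t_k$ with $k\ge1$, we find that the completed image contains
\[
\Ad(\gamma_k\nu(\xi)^{-n})\Lie U_O\ \supset\ \xi^{-1}\Ad(\gamma_k)\Lie U_O.
\]
By \eqref{eq:span} and the Nakayama lemma, it contains $\fg\otimes\xi^{-1}O$. This proves \ref{DS:an}.

\smallskip
\emph{The remaining claims.} The argument above works for any tower whose limit is a field over which $G$ is totally isotropic and $\cE$ is trivial away from $D$. For \ref{DS:et}, we fix an $x$ and apply it to the tower of finite extensions of $k_x$. The limit is algebraically closed, so the assumptions hold by \cite[Proposition III.3.1]{FS24}. Thus, $\cE$ is trivial away from $D$ over some finite $k'/k_x$, which we enlarge to split $G$. By \cite[Corollary 2.1.20]{BC22}, this $k'$ is the fiber at $x$ of a finite \'etale cover of a rational neighborhood of $x$. We then apply \ref{DS:an} at a point of this cover above $x$.

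For \ref{DS:SL}, the complement of $D$ in the schematic curve of the perfectoid field $k_x^\flat$ is an affine Dedekind scheme, see \cite[th\'eor\`eme 7.3.3]{FF18}. Torsors under $\SL_n$ or $\Symp_{2n}$ over such a scheme are trivial. By GAGA \cite[Proposition II.2.7]{FS24}, the assumptions of \ref{DS:an} therefore hold at every $x$.
\end{proof}

For reductive groups, the only obstruction comes from the abelianization.

\begin{cor}\label{cor:reductive}
Let $G$ be a reductive $K$-group with $\#\pi_1(G^\der)$ invertible in $K$. A $G$-bundle $\cE$ is \'etale locally trivial away from $D$ if and only if so is the $(G/G^\der)$-bundle $\cE/G^\der$.
\end{cor}

\begin{proof}
Only the sufficiency needs an argument. After an \'etale localization, $\cE/G^\der$ has a trivialization $\sigma$ away from $D$, the group $G$ is split over $\Bp(A)$, and $\cE$ is trivial over $\Bp(A)$ (see the proof of \cite[Proposition 2.1]{CY23}). The map $G\to G/G^\der$ then has a section over $\Bp(A)$. Hence the preimage of $\sigma$ in $\cE$, which is a $G^\der$-torsor over $B(A)[\frac1\xi]$ with a gluing isomorphism, has a $\Bd(A)$-point. It thus extends to a $G^\der$-bundle, to which Theorem \ref{thm:DS}~\ref{DS:et} applies.
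\end{proof}

\begin{prop}\label{prop:fail}
If a reductive $K$-group $G$ is not semisimple, then there are a perfectoid field $F$ over $K$, a $\bZ_p$-extension $F_\infty/F$, and a $G$-bundle $\cE$ over $F$ such that every perfectoid $F$-algebra $A$ over which $\cE$ is trivial away from $D$ splits $F_\infty/F$.
\end{prop}

This rules out \'etale covers. It also rules out smooth covers, for any notion of smoothness under which a quasi-compact smooth space over a field has only finitely many geometric connected components: the geometric fiber of $\Spa(A,A^+)\to\Spa F$ surjects onto $\bZ_p$ whenever $A\ne0$.

\begin{proof}
Let $\Omega$ be the completed algebraic closure of $K$, and let $F$ be the completion of $\Omega(T^{1/p^\infty})$ for the Gauss norm. Artin--Schreier--Witt theory for the residue field supplies an $F_\infty/F$. The connected center of $G$ is a nontrivial torus isogenous to $H:=G/G^\der$, so there is a continuous homomorphism $\bZ_p\to G(K)$ that embeds $\bZ_p$ into $H(K)$. We let $\cE$ be the bundle associated with the $G(K)$-torsor induced from $F_\infty/F$.

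If $\cE$ is trivial away from $D$ over $A$, then $\cE/G^\der$ comes from $\Gr_H^{\Bp}(A)$. Over $\Omega$ this Grassmannian is the constant sheaf $X_*(H)$. Thus, on each piece of a clopen partition, $\cE/G^\der$ is pulled back from $\Omega$. Being trivial at geometric points, it is then trivial. By \cite[Theorem III.2.4]{FS24}, the induced $H(K)$-torsor is trivial over $A$. Since $H(K)\to H(K)/\bZ_p$ has a continuous section, so is the $\bZ_p$-torsor.
\end{proof}

\begin{rem}
The isotropy assumption cannot be dropped from Theorem \ref{thm:DS}~\ref{DS:an}. Let $G$ be the norm one group of a central division $K$-algebra of prime degree $\ell\ne p$, and let $F$ be the completion of $K(\pi^{1/p^\infty})$. Then $G_F$ is anisotropic, so \eqref{eq:BTR} shows that a $G$-bundle over $F$ that is trivial away from $D$ is trivial. Let $\chi$ be the character of the unramified $\bZ_p$-extension of $F$, and let $\gamma\in G(K)$ generate a copy of $\bZ_p$. The homomorphisms $\gamma^{p^n\chi}$ converge to the trivial one, so they define a $G$-bundle over the ring of continuous maps $\mathbb N\cup\{\infty\}\to F$. This bundle is trivial at $\infty$, but it is not trivial away from $D$ at any $n\in\mathbb N$.
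\end{rem}

\section{Abelian schemes suffice}\label{sec:tate}

From now on $K=\bQ_p$. By a $\bZ_p$-local system over $A$ we mean a lisse sheaf of finite free $\bZ_p$-modules on $\Spec A$, equivalently, on $\Spa(A,A^\circ)$.

\begin{thm}\label{thm:tate}
Let $\bL$ be a $\bZ_p$-local system over a perfectoid $\bQ_p$-algebra $A$.
\begin{enumerate}
\item\label{T:symp} If $\bL$ is equipped with a perfect alternating pairing $\bL\times\bL\to\bZ_p(1)$, then there are a finite \'etale cover $A\to A'$, a principally polarized abelian $A'$-scheme $\cA'$, and an isomorphism $T_p\cA'\cong\bL_{A'}$ that respects the pairings.
\item\label{T:all} In general, $\bL$ is a direct summand of $T_p\cA$ for an abelian $A$-scheme $\cA$.
\end{enumerate}
\end{thm}

We begin by recalling how Tate modules appear on the curve. We fix $g\ge1$ and the $g$-th power of a supersingular elliptic curve over $\mathbb F_p$, with its product polarization. Its rational Dieudonn\'e module is a symplectic $\bQ_p$-vector space $N$. The latter defines a vector bundle $\cN$ on every $X_S$, of slope $\frac12$ and with a perfect alternating pairing into $\cO(1)$. On the annulus, $\cN$ is $N\otimes B(A)$ with the constant form. For a Lagrangian $y\subset N\otimes A$, we let $\cN_y\subset\cN$ consist of the sections whose restriction to $D$ lies in $y$. The pairing of $\cN_y$ is perfect with values in $\cO(1)(-D)\cong\bQ_p(1)\otimes\cO$.

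The universal polarized deformation of our abelian variety is an abelian scheme $\cA^{\mathrm{univ}}$ over a power series ring over $\bZ_p$ in $m:=g(g+1)/2$ variables. On the generic fiber $\mathfrak D$ of this deformation space, the Hodge filtration gives an \'etale period map $\mathrm{per}$ to the Lagrangian Grassmannian of $N$, see \cite[Proposition 5.17]{RZ96}. For a perfectoid $A$ and a $d\in\mathfrak D(A)$, there is an isomorphism
\begin{equation}\label{eq:SW}
V_p\cA^{\mathrm{univ}}_d\otimes_{\bQ_p}\cO\cong\cN_{\mathrm{per}(d)}
\end{equation}
that respects the pairings, see \cite[Sections 5.1, 6.3, and 6.5]{SW13} and \cite[Sections 17.5, 24.2, and 24.3]{SW20}.

The link between unobstructedness and the absence of extra endomorphisms that we use below is due to Ivanov and Weinstein \cite{IW20}, who used it to prove cohomological smoothness.

\begin{proof}[Proof of Theorem \ref{thm:tate}]
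For \ref{T:symp}, we may assume that $\bL$ has constant rank $2g>0$. We write $N=N_0\oplus N_1$, where $N_0:=\mathrm{per}(0)$ and $N_1$ is a complementary Lagrangian. This decomposes $\fsp(N)=\fu\oplus\mathfrak l\oplus\fu^-$, where $\fu$ maps $N_0$ to $N_1$ and $\mathfrak l$ preserves both summands. We fix a basis of $\fu\cong\bQ_p^m$ and identify $y\in\bA^m$ with the Lagrangian $(1+y)N_0$. Since $\mathrm{per}$ is \'etale, it has a section over the polydisc $\mathfrak B:=\{|y_k|\le|p|^e\}$ for some integer $e$. We choose the point
\[
y^*:=(p^{e+1/3},p^{e+1/9},\dots,p^{e+1/3^m})\in\mathfrak B(\overline\bQ_p)
\]
and let $d^*\in\mathfrak D(\overline\bQ_p)$ be its lift.

\smallskip
\emph{The tower.} Let $K_0=\bQ_p(y^*)\subset K_1\subset\cdots$ be finite extensions that exhaust $\overline\bQ_p$. Let $A_n$ be the $(A\otimes_{\bQ_p}K_n)$-algebra that parametrizes the pairing preserving isomorphisms $\bL/p^n\cong\cA^{\mathrm{univ}}_{d^*}[p^n]$. Each $A_n$ is a finite \'etale cover of $A$, so it is perfectoid by almost purity. The limit $A_\infty$ of this tower is a $\bC_p$-algebra over which $\bL\cong T_p\cA^{\mathrm{univ}}_{d^*}$. Setting $\cL:=\bL\otimes_{\bZ_p}\cO$, we obtain from \eqref{eq:SW} a pairing preserving isomorphism
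\begin{equation}\label{eq:inf}
\cL\cong\cN_{y^*}\quad\text{over}\quad A_\infty.
\end{equation}

\emph{The Frobenius equation.} On the annulus, $\cL$ is a projective $B_0$-module with a perfect pairing $\langle\,,\rangle$ into $\xi B_0$. Let $I$ be the $\Symp(N)$-torsor of symplectic isomorphisms from $(\cL,\xi^{-1}\langle\,,\rangle)$ to $N\otimes B_0$, and set $Z:=\bA^m\times I$. Let $\mu$ act as $1$ on $N_0$ and as $\xi$ on $N_1$, so that it scales the form by $\xi$. For $(u,h)\in Z$, the map
\[
a(u,h):=(1+u)\circ\mu\circ h
\]
is a pairing preserving isomorphism from $\cL$ onto $\cN_{\theta(u)}$ over the annulus. After inverting $\xi$, we obtain a smooth morphism $a$ from $Z$ to the scheme of pairing preserving isomorphisms $\cL\cong\cN$. The gluing isomorphisms of $\cL$ and $\cN$ identify the two pullbacks of the latter scheme to $C_0$. We call this pullback $Y$ and set $\alpha:=\ph^*a$ and $\beta:=\iota^*a$. A solution $(u,h)$ then amounts to a $u$ together with a pairing preserving isomorphism of vector bundles $\cL\cong\cN_{\theta(u)}$ on the curve. In particular, \eqref{eq:inf} and a lift $u\in B_\infty^m$ of $y^*$ give a $z\in\cM(A_\infty)$.

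\smallskip
\emph{The solution $z$ is unobstructed.} We identify the tangent space at $a(z)$ with $\fsp(N)\otimes B_\infty[\frac1\xi]$ by left multiplication. Varying $h$ contributes
\[
\fsp(\cN_{y^*})=\Ad(1+u)\big((\xi\fu\oplus\mathfrak l\oplus\xi^{-1}\fu^-)\otimes B_\infty\big)
\]
to the image of $da$, and varying $u$ contributes $\fu\otimes B_\infty$. This image is therefore the module that underlies the vector bundle
\[
\Lambda:=\fsp(\cN)+\fsp(\cN_{y^*}),
\]
which is defined over $\bC_p$. Over every perfectoid $A_\infty$-algebra, the cokernel of $L_z$ is the $H^1$ of $\Lambda$. Over $\bC_p$, the bundle $\Lambda$ is a direct sum of bundles $\cO(\lambda)$, and those with $\lambda>0$ have no $H^1$ over any affinoid perfectoid base, see \cite[Theorem II.2.14 and Proposition II.2.5]{FS24}. A summand with $\lambda\le0$ would give a nonzero section of $\Lambda^\vee$. It thus suffices to show that $H^0(\Lambda^\vee)=0$ over $\bC_p$.

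The trace form identifies $\Lambda^\vee$ with $\fsp(\cN)\cap\fsp(\cN_{y^*})$. Since $N$ is isoclinic, the endomorphisms of $\cN$ over $\bC_p$ are those of the isocrystal $N\otimes\breve\bQ_p$. Hence a section of $\Lambda^\vee$ is an $X\in\fsp(N)\otimes\breve\bQ_p$ that preserves the Lagrangian $y^*$. This means that the $\fu$-component of $\Ad(1-y)X$ vanishes at $y=y^*$. Its coordinates are polynomials in $y$ of degree $\le2$ over $\breve\bQ_p$. By the uniqueness of ternary expansions, the monomials of degree $\le2$ in $y^*$ have valuations that are distinct modulo $\bZ$, so they are linearly independent over $\breve\bQ_p$. The polynomials therefore vanish identically, and $X$ preserves every Lagrangian. Every line is an intersection of Lagrangians, so $X$ is a scalar, and hence $X=0$.

\smallskip
\emph{The abelian scheme.} Theorem \ref{thm:approx} now gives a $(u_j,h_j)\in\cM(A_j)$ that is close to $z$ in the limit. In particular, we may assume that the coordinates of $p^{-e}\theta(u_j)$ are topologically nilpotent in $A_\infty$, and then in $A_j$ after enlarging $j$. Thus, $\theta(u_j)\in\mathfrak B(A_j)$ lifts to a $d\in\mathfrak D(A_j)$, and
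\[
\bL\otimes\cO\cong\cN_{\theta(u_j)}\cong V_p\cA^{\mathrm{univ}}_d\otimes\cO\quad\text{over}\quad A':=A_j.
\]
The functor from $\bQ_p$-local systems to vector bundles on the curve is fully faithful \cite[Corollary II.2.20]{FS24}. Hence $\bL_{A'}$ is identified with a lattice in $V_p\cA^{\mathrm{univ}}_d$ that is self-dual for the Weil pairing. By quasi-compactness, this lattice is commensurable with $T_p\cA^{\mathrm{univ}}_d$. As $p$ is invertible in $A'$, it is the Tate module of an abelian scheme $\cA'$ related to $\cA^{\mathrm{univ}}_d$ by a $p$-power quasi-isogeny. By self-duality, the induced polarization of $\cA'$ is principal. This proves \ref{T:symp}.

For \ref{T:all}, we apply \ref{T:symp} to $\bL\oplus\bL^\vee(1)$ with its hyperbolic pairing, and we let $f\colon\Spec A'\to\Spec A$ be the resulting cover. The restriction of scalars $\cA'':=\Res_{A'/A}\cA'$ is an abelian $A$-scheme with
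\[
T_p\cA''\cong f_*f^*(\bL\oplus\bL^\vee(1)).
\]
The unit and the trace of $f$ split $\bL[\frac1p]$ off $V_p\cA''$. Let $\bL'$ be the intersection of the complement with $T_p\cA''$. Then $\bL\oplus\bL'$ is a lattice in $V_p\cA''$, so it is the Tate module of an abelian scheme $\cA$ isogenous to $\cA''$.
\end{proof}

\begin{rem}
Already the case $\bL=\bZ_p\oplus\bZ_p(1)$ has content. The proof gives an elliptic curve with good supersingular reduction over a finite extension of the completion of $\bQ_p(\mu_{p^\infty})$, all of whose $p$-power torsion points are rational. By the theorem of Imai \cite{Ima75} on the finiteness of cyclotomic torsion, no such curve descends to a finite extension of $\bQ_p$. Thus, the passage to the completion is essential in Theorem \ref{thm:tate}.
\end{rem}

\end{document}
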